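\documentclass[aps,pre,preprint]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\begin{document}

\title{Upper bound on the order parameter exponent of directed
percolation automata from a rigorous coherent anomaly}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The order parameter exponent of the one-dimensional bond directed
percolation automaton is proved to satisfy $\beta<1/2$. For every
attractive Domany--Kinzel automaton the concentration obeys
$c\ge\sqrt{2(p-p_c)}$. Both results improve on the mean-field bound
$\beta\le1$. They follow from an exact formula for $c$ in terms of finite
clusters.
\end{abstract}

\maketitle

The critical exponents of directed percolation (DP) are not known exactly,
even in one space dimension. Their accepted values come from simulations,
series expansions and extrapolated cluster approximations. None of these
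methods has a controlled error.

\'Odor \cite{odor} applied the coherent anomaly method (CAM) \cite{suz} to
the stochastic Rule 18 cellular automaton (CA), as a member of the DP class.
He estimated the order parameter exponent as $\beta=0.2796(2)$. Jensen's
series for bond DP later gave $0.276486(8)$ \cite{jen}. As far as I know, the
best upper bound that has been proved is still the mean-field one,
$\beta\le1$ \cite{ab}. Durrett and Tanaka \cite{dt} obtained inequalities
between the exponents. Duminil-Copin, Tassion and Teixeira \cite{dtt} proved
box-crossing estimates at the critical point, from which Sakai \cite{sak}
deduced hyperscaling. For undirected planar percolation $\beta<1$ is due to
Kesten and Zhang \cite{kz}. Here I prove that $\beta<1/2$ for bond DP.

In the CAM every finite approximation has a classical singularity, and the
true exponent is inferred from the growth of the amplitude with the cluster
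size. I replace the approximations by inequalities
$c(p)\ge a_n(p)(p-p_c)^{1/2}$, where $p_c$ is the true critical point and
$a_n$ is determined by $n$ time steps. I then show that $a_n(p_c)$ grows at
least as a power of $n$.

The systems considered are the Domany--Kinzel automata \cite{dk}. The sites
are the points $v=(x,t)$ with $x+t$ even, and $v$ has the parents
$v^\pm=(x\pm1,t-1)$. It becomes occupied with the following probabilities:
\begin{verbatim}
        parents :        0 0      0 1      1 0      1 1
        probability :     0        p        p        q
\end{verbatim}
Bond DP is $q=2p-p^2$, site DP is $q=p$, and Rule 18 restricted to one
sublattice is $q=0$. An \emph{attractive line} is a nondecreasing function
$q(p)$ on $1/2<p<1$ with $p\le q(p)\le1$. On such a line the evolution is
monotone in $p$ and in the initial state. The order parameter $c$ is the
limit of the concentration $c_t$ from the full lattice, and
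$p_c=\inf\{p:c>0\}$. I define
\[
\beta=\limsup_{p\downarrow p_c}\frac{\ln c(p)}{\ln(p-p_c)},
\]
so no power law is assumed.

Put $b=2p-q$. Independently at each site, let both bonds from the parents be
open with probability $b$, only the left or only the right one with
probability $q-p$ each, and neither with probability $1-q$. Write $u\to v$ if
$u=v$ or an open path leads forward in time from $u$ to $v$. The CA occupies
exactly the sites reached from the initial set. Let $\theta_t$ be the
probability that the origin is connected to time $t$, and
$\theta=\lim\theta_t$.

Call $u$ a \emph{common ancestor} for $v$ if $u\to v^-$ and $u\to v^+$. It is
a \emph{last} one if it leads to no other common ancestor. The pair $(u,v)$
is a \emph{loop} if $u$ is a last common ancestor and both bonds into $v$ are
open. Let $\Pi(x,t)$ be the probability that the origin and $(x,t)$ form a
loop, and set
\begin{equation}
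\kappa_n=p-\frac12\sum_{t\le n}\sum_x x^2\,\Pi(x,t),\qquad
T=\frac12\sum_{x,t}t(t-1)\,\Pi(x,t).
\end{equation}
The $\kappa_n$ are polynomials in $p$ and $q$, and they decrease to a limit
$\kappa$. The first are
\[
\kappa_2=p,\qquad \kappa_3=p-bp^3(q-p),\qquad
\kappa_4=\kappa_3-4bp^4(q-p)^2 .
\]

\medskip\noindent
\textbf{Theorem 1.} \emph{On every attractive line and for $p_c<p<1$, both
$\kappa$ and $T$ are positive and finite, and}
\begin{equation}
c=p\,b^{-1/2}\,(\kappa T)^{-1/4}. \label{exact}
\end{equation}
\emph{Moreover, for every $n\ge2$,}
\begin{equation}
c\ \ge\ a_n\,(p-p_c)^{1/2}\ \ge\ \sqrt{2(p-p_c)},\qquad
a_n=\Bigl(\frac{2p^2}{b\,\kappa_n}\Bigr)^{1/2}. \label{cam}
\end{equation}
\emph{In particular $\beta\le1/2$.}

\medskip\noindent
\textbf{Theorem 2.} \emph{For bond DP there are constants $A>0$ and
$\beta^*<1/2$ such that $c(p)\ge A\,(p-p_c)^{\beta^*}$ for $p_c<p<1$.}
\medskip

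The proofs use planarity in the following form. If one path is weakly to the
left of another at some time and weakly to its right at another time, they
share a site in between. Hence the pointwise maximum and minimum of two open
paths are open paths.

\medskip\noindent
\textbf{Lemma 1.} \emph{If $o$ is a common ancestor for $v$, then $o$ leads
to exactly one last common ancestor. It is the last site $u_*$ shared by the
rightmost open path $\gamma$ from $o$ to $v^-$ and the leftmost open path
$\gamma'$ from $o$ to $v^+$.}

\emph{Proof.} After the time $t_*$ of $u_*$ we have $\gamma<\gamma'$. Let
$u=(x_u,t_u)$ be any common ancestor with $o\to u$. It lies on an open path
$\pi\le\gamma$ from $o$ to $v^-$, and on an open path $\pi'\ge\gamma'$ from
$o$ to $v^+$. Thus $\gamma'(t_u)\le x_u\le\gamma(t_u)$, which forces
$t_u\le t_*$. Now $\pi(t_u)\ge\gamma'(t_u)$ and
$\pi(t_*)\le\gamma(t_*)=\gamma'(t_*)$. So $\pi$ meets $\gamma'$ between these
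times, and $u\to u_*$. As this holds for every such $u$, the site $u_*$ is
last and no other one is. $\square$
\medskip

For $v\ne o$, inclusion--exclusion and Lemma 1 give
\[
\mathbf 1\{o\to v\}=\sum_\pm\mathbf 1\{o\to v^\pm\}\,\mathbf 1\{v^\pm\to v\}
-\sum_u\mathbf 1\{o\to u\}\,\mathbf 1\{(u,v)\text{ is a loop}\}.
\]
In each product the two factors depend on disjoint time intervals. The pair
connectedness $\tau(x,t)=\Prob((0,0)\to(x,t))$ therefore satisfies
\begin{equation}
\tau(x,t)=\delta_{x,0}\delta_{t,0}+p\,\tau(x-1,t-1)+p\,\tau(x+1,t-1)
-(\tau*\Pi)(x,t), \label{ren}
\end{equation}
where $*$ is the space-time convolution. An equation of this form underlies
the non-nodal graph expansion of Essam and co-workers \cite{ess,jen}. There
the kernel is an alternating sum over graphs. What I need from Lemma 1 is
that $\Pi$ is a probability, so that $\Pi\ge0$.

For $0<z<1$ let $S(z)=\sum\tau(x,t)z^t$ and $X(z)=\sum x^2\tau(x,t)z^t$. Both
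$\tau$ and $\Pi$ are even in $x$ and vanish for $|x|>t$. Summing
Eq.~(\ref{ren}) against $z^t$ and $x^2z^t$ gives
\begin{align}
\frac1{S(z)}&=1-2pz+\sum_{x,t}\Pi(x,t)\,z^t, \label{S}\\
\frac{X(z)}{2zS(z)^2}&=p-\frac12\sum_{x,t}x^2\,\Pi(x,t)\,z^{t-1}. \label{X}
\end{align}
The left side of Eq.~(\ref{X}) is positive. Letting $z\uparrow1$ shows that
$\kappa\ge0$.

Next I recall two known tools, with proofs adapted to the present family.
They are the duality of Katori \emph{et al.} \cite{kat} and Durrett's
comparison of edge speeds \cite{dur}. Let $r_t$ be the rightmost site at time
$t$ reached from the half-line $x\le0$. Let $l_t$ be the leftmost one reached
from $x\ge0$. The mean $\E r_t$ is finite, since straight paths from
different sites are open independently. By the subadditive ergodic theorem
\cite{dur,lig}, almost surely
\[
r_t/t\to\alpha,\qquad l_t/t\to-\alpha,\qquad
\alpha=\lim\E r_t/t\in[-\infty,1].
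\]

\medskip\noindent
\textbf{Lemma 2.} \emph{On an attractive line $\theta=bc/p^2$. For $p>p_c$
one has $\alpha\ge2(p-p_c)$.}

\emph{Proof.} Let $\xi_t^B$ be the occupied set grown from $B$, and put
$y=1-b/p^2\in(-1,1)$. Then $1-(1-y)p=1-b/p$ and $1-(1-y)q=(1-b/p)^2$. For a
finite set $D$ it follows that $\E\,y^{|\xi_1^B\cap D|}=(1-b/p)^m$, where $m$
counts the pairs in $B\times D$ at distance one (and $0^0=1$). This is
symmetric in $B$ and $D$, so iteration gives
$\E\,y^{|\xi_t^B\cap D|}=\E\,y^{|B\cap\xi_t^D|}$. With $B$ full and $D$ a
single site,
\[
1-bc_t/p^2=\E\,y^{|\xi_t^{\{0\}}|}.
\]
Any $k$ particles die within $k$ steps if no site with exactly one occupied
parent becomes occupied. Since $p<1$, this has probability bounded below in
terms of $k$. So the particle number diverges on survival, and the right side
tends to $1-\theta$.

For the second claim let $r^B$ be the right edge grown from $B$ in a fixed
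number of steps. If $x>\max B$, then
\[
r^{B\cup\{x\}}-r^B=(r^{\{x\}}-r^B)^+\ \ge\ r^{(-\infty,x]}-r^{(-\infty,x-2]},
\]
and the last difference has mean 2. Take $p'<p$ and change the parameter from
$p'$ to $p$ one time step after another, using the monotone coupling. With
probability $p-p'$ a change adds a particle to the right of all those present
before the change. Each change therefore raises $\E r_t$ by at least
$2(p-p')$, and $\alpha(p)\ge\alpha(p')+2(p-p')$. If $p'>p_c$, the origin
survives with positive probability. Then $l_t\le r_t$ for all $t$, so
$\alpha(p')\ge0$. Now let $p'\downarrow p_c$. $\square$
\medskip

\emph{Proof of Theorem 1.} For $p>p_c$ the numbers $\alpha$, $\theta$ and $c$
are positive. Let $G$ be the event that the origin is connected to time $t$
and that $(x,t)$ is reached from time 0. Put $s=\lfloor t/2\rfloor$. Cutting
both connections at time $s$ gives two independent events, so
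\[
0\le\theta_sc_{t-s}-\Prob(G)\le(\theta_s-\theta)+(c_{t-s}-c).
\]
Thus $\Prob(G)\to\theta c$ uniformly in $x$.

On $G$, planarity shows that the origin is connected to $(l_t,t)$ and to
$(r_t,t)$. If $l_t\le x\le r_t$, a path from time 0 to $(x,t)$ meets one of
these two connections. Hence
\[
0\le\Prob(G)-\tau(x,t)\le2\Prob(r_t<|x|),\qquad
\tau(x,t)\le\Prob(r_t\ge|x|).
\]
For each $\eta>0$, therefore, $\tau\to\theta c$ uniformly on
$|x|\le(\alpha-\eta)t$, and $\tau\to0$ uniformly on $|x|\ge(\alpha+\eta)t$.
The sites have spacing 2, so $\sum_x\tau\sim\theta c\alpha t$ and
$\sum_xx^2\tau\sim\theta c\alpha^3t^3/3$. As $z\uparrow1$,
\[
S(z)\sim\frac{\theta c\,\alpha}{(1-z)^2},\qquad
X(z)\sim\frac{2\theta c\,\alpha^3}{(1-z)^4}.
\]
Equation (\ref{X}) now becomes
\begin{equation}
\alpha=\kappa\,\theta c . \label{speed}
\end{equation}
With Lemma 2, $\kappa\le\kappa_n\le p$ and $b\le p$, this proves
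Eq.~(\ref{cam}).

Since $1/S$ vanishes to second order at $z=1$, Eq.~(\ref{S}) and monotone
convergence give $\sum\Pi=2p-1$, then $\sum t\Pi=2p$, and finally
\[
\frac1{\alpha\theta c}
=\lim_{z\uparrow1}\sum_{x,t}\Pi(x,t)\,\frac{z^t-1+t(1-z)}{(1-z)^2}=T .
\]
Together with Eq.~(\ref{speed}) this yields $\kappa T=(\theta c)^{-2}$, which
is Eq.~(\ref{exact}). $\square$
\medskip

At $q=1$ we have $c=1$, $p_c=1/2$ and $\theta c=2(p-p_c)/p^2$. The linear
lower bound on $\theta c$ is thus of the right order for the family as a
whole, and Theorem 2 needs a further input.

Consider bond DP at $p_c$. Let $V(m,n)$ and $H(m,n)$ be the probabilities
that $[0,m]\times[0,n]$ contains an open path from time 0 to time $n$ (a
vertical crossing) and from its left side to its right side, respectively. By
Theorem 1.3 of Ref.~\cite{dtt} there is an $\varepsilon>0$ such that, for
every large $n$ and some integer $w=w_n$,
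\begin{equation}
V(w,3n),\ H(3w,n)\ge\varepsilon,\qquad
V(3w,n),\ H(w,3n)\le1-\varepsilon. \label{box}
\end{equation}
Take $n$ large and even. Column $i$ is the strip $iw\le x\le(i+1)w$, row $j$
is $jn\le t\le(j+1)n$, and cell $(i,j)$ is their intersection. By
translation, reflection and time reversal, Eq.~(\ref{box}) holds for all
boxes of cells with these shapes, and in both horizontal directions. Time
reversal also gives $c_n=\theta_n$. I use Harris' inequality \cite{har}
throughout: increasing events are positively correlated, and so are
decreasing events. The letter $K$ denotes positive constants independent of
$n$.

A \emph{track} is a sequence of columns $i_0,\dots,i_J$ with increments 0
or 2. Call it open if
\begin{itemize}
\item for each $j\le J$, column $i_j$ has a vertical crossing $\Gamma_j$ of
rows $j-1$ and $j$;
\item for each $j<J$, the box formed by columns $i_j,\dots,i_{j+1}$ in row
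$j$ is crossed in both horizontal directions.
\end{itemize}
This has probability at least $\varepsilon^{3J+1}$. In row $j$, either
$\Gamma_j$ and $\Gamma_{j+1}$ meet, or one of the horizontal crossings leads
from the first to the second. So an open track contains an open path which
follows $\Gamma_0$ in row $-1$, follows $\Gamma_J$ in row $J$, and stays in
columns $i_j,\dots,i_{j+1}$ in each row $j$ between.

The next two lemmas show that the loops of each scale remove a fixed fraction
of $\kappa_n$. The bounds on $\tau$ in the first proof follow Sakai's method
\cite{sak}.

\medskip\noindent
\textbf{Lemma 3.} \emph{At $p_c$, $\kappa_n\le Kw/(n\theta_n^2)$.}

\emph{Proof.} Put $z=1-1/n$. By Eq.~(\ref{X}) and $\kappa\ge0$,
\begin{equation}
\frac{X(z)}{2zS(z)^2}=\kappa+\frac12\sum x^2\Pi(x,t)(1-z^{t-1})
\ge(1-e^{-1})\,\kappa_n. \label{cut}
\end{equation}

To bound $S$ below, take even $x\in[0,w]$ and even $t\in[3n,4n]$. Require the
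following:
\begin{itemize}
\item an open path of $n$ steps leaving the origin, and one arriving at
$(x,t)$;
\item vertical crossings of columns $-1$ and $1$ during $[0,4n]$, supplied by
constant tracks;
\item crossings of $[-w,2w]$ in both directions during each of $[0,n]$,
$[n,2n]$ and $[t-n,t]$.
\end{itemize}
The path from the origin either hits a vertical crossing, or stays between
the two and is led to one of them by a horizontal crossing. In the same way
$(x,t)$ is reached from a vertical crossing during $[t-n,t]$. During $[n,2n]$
each vertical crossing leads to the other. Hence $\tau(x,t)\ge\theta_n^2/K$,
and
\begin{equation}
S(z)\ge nw\theta_n^2/K. \label{Slow}
\end{equation}

To bound $X$ above, note that the origin reaches the line $x=w$ with
probability at most $\theta_n/\varepsilon$. Indeed, this event and a vertical
crossing of cell $(0,0)$ together imply survival to time $n$. Now let
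$(k+2)w\le x<(k+3)w$ with $k\ge0$, and $(j-1)n<t\le jn$. A path from the
origin to $(x,t)$ produces three events on disjoint sets of bonds. The origin
reaches the line at $w$, columns $1,\dots,k$ are crossed in turn by time
$jn$, and $(x,t)$ is reached from the line at $x-w$.

For the middle event, record the row in which each column crossing starts.
There are at most $\binom{k+j}{j}$ such nondecreasing sequences. Given the
sequence, at least $k-j$ specified cells in distinct columns are crossed from
left to right. So this event has probability at most
\[
\binom{k+j}{j}(1-\varepsilon)^{k-j}\le L^j(1-\varepsilon^2)^k,\qquad
L=\frac{1+\varepsilon}{\varepsilon(1-\varepsilon)} .
\]
It follows that
$\tau(x,t)\le(\theta_n/\varepsilon)^2\min\{1,L^j(1-\varepsilon^2)^k\}$. The
sum over $k$ of $(k+3)^2$ times this minimum is at most $Kj^3$, and
$z^t\le e^{1-j}$. Adding the terms with $|x|<2w$ and using Eq.~(\ref{Slow}),
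\[
X(z)\le4w^2S(z)+Knw^3\theta_n^2\le Kw^2S(z).
\]
Equations (\ref{cut}) and (\ref{Slow}) finish the proof. $\square$

\medskip\noindent
\textbf{Lemma 4.} \emph{At $p_c$,
$\kappa_n-\kappa_{17n}\ge w/(Kn\theta_n^2)$.}

\emph{Proof.} I force a loop to form around a slanted obstacle. Call cell
$(i,j)$ \emph{dead} if
\begin{itemize}
\item in rows $j,j+1$, column $i-1$ is not crossed leftwards and column $i+1$
is not crossed rightwards;
\item the box formed by columns $i-1,i,i+1$ in row $j+1$ is not crossed
vertically.
\end{itemize}
No open path from a dead cell reaches time $(j+2)n$.

Require the cells $(2j-4,j)$ and $(2j-3,j)$ to be dead for $5\le j\le10$.
They cover the straight segment $\sigma$ from $(6w,5n)$ to $(18w,11n)$. This
event has probability at least $\varepsilon^{36}$. It involves only rows
$5,\dots,11$, and in row $j$ only columns $2j-7,\dots,2j-2$.

Require also that the two tracks
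\[
i_j=2\max(j-5,0),\qquad i_j'=2\min(j,12),\qquad 0\le j\le17,
\]
be open. In row $j\in\{5,\dots,11\}$ they use columns $2j-10,\dots,2j-8$ and
$2j,\dots,2j+2$. They are therefore independent of the dead cells, and the
whole event has probability at least $1/K$.

On this event choose the same $\Gamma_0$ and $\Gamma_{17}$ for both tracks.
This gives open paths $\lambda$ and $\lambda'$ from a site $o$ at time $-n$
to a site $o'$ at time $18n$. They agree up to time 0 and from time $17n$ on.
The first passes to the left of $\sigma$ and the second to its right. No open
path from $o$ to $o'$ touches $\sigma$, so each passes on one side. Among
these paths let $\gamma$ be the rightmost passing on the left, and $\gamma'$
the leftmost passing on the right. Then $\lambda\le\gamma$ and
$\gamma'\le\lambda'$.

We have $\gamma<\gamma'$ during $[5n,11n]$, and $\gamma\ge\gamma'$ at times 0
and $17n$. So they share a last site $u$ before time $5n$ and a first site
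$v$ after time $11n$. Both sites lie between $\lambda$ and $\lambda'$, which
gives
\[
0\le t_u<5n,\quad 0\le x_u\le11w,\qquad 11n<t_v\le17n,\quad x_v\ge12w .
\]

The paths $\gamma$ and $\gamma'$ enter $v$ from $v^-$ and $v^+$. Take any
open path from $o$ to $v^-$ and continue it along $\gamma$. It is strictly to
the left of $\gamma'$ at time $t_v-1$, so it cannot pass to the right of
$\sigma$. Hence it lies weakly to the left of $\gamma$. Thus $\gamma$ gives
the rightmost path from $o$ to $v^-$, and likewise $\gamma'$ gives the
leftmost path to $v^+$. By Lemma 1, $(u,v)$ is a loop.

In addition, an open path of $n$ steps arrives at $u$ and another leaves $v$.
For fixed $u$ and $v$ these two events and the loop use disjoint time
intervals. There are at most $60wn$ choices of $u$, so a union bound gives
\[
\frac1K\le60\,wn\,\theta_n^2\sum_{n<t\le17n}\ \sum_{x\ge w}\Pi(x,t)
\le\frac{120\,n\theta_n^2}{w}\,(\kappa_n-\kappa_{17n}).\quad\square
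\]

\emph{Proof of Theorem 2.} By Lemmas 3 and 4,
$\kappa_{17n}\le(1-1/K)\kappa_n$ at $p_c$ for all large even $n$. Since
$\kappa_n$ is nonincreasing, there is a $\psi>0$ such that
\begin{equation}
\kappa_n(p_c)\le Kn^{-\psi}\qquad\text{for all }n\ge2. \label{anom}
\end{equation}
For bond DP $a_n^2=2/\kappa_n$, so this is the announced growth of the
amplitude.

The event defining $\Pi(x,t)$ depends on at most $t(t+1)$ bonds, whence
$|d\Pi/dp|\le t(t+1)$. Summing with the weights $x^2$ gives
\[
\kappa_n(p)\le Kn^{-\psi}+Kn^6(p-p_c).
\]
Choose $n=\lceil(p-p_c)^{-1/(6+\psi)}\rceil$ in Eq.~(\ref{cam}). Then
$c^2\ge(p-p_c)^{6/(6+\psi)}/K$, which is the claim with
$\beta^*=3/(6+\psi)$. $\square$
\medskip

Table~\ref{tab} compares the results with earlier ones. The bounds are
unconditional, but they do not sharpen the numerical estimates, and I have no
useful value for $1/2-\beta^*$. They also do not cover Rule 18 directly. For
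$q<p$, Eq.~(\ref{ren}) still defines a kernel, but
$\Pi(\pm1,3)=bp^3(q-p)$ is then negative. The inequality $\beta<1/2$ passes
to Rule 18 only under the hypothesis of DP universality, which is also used
in Ref.~\cite{odor}.

In conclusion, the order parameter of the attractive Domany--Kinzel automata
has an exact expression in terms of finite loops. Truncating the loop sum
$\kappa$ gives square-root lower bounds whose amplitudes increase with the
cluster size. For bond DP these amplitudes diverge at the critical point at
least as a power, and so $\beta$ is less than half of its mean-field value.

\begin{table}[h]
\caption{Estimates and proved bounds for $\beta$ in one space dimension.}
\label{tab}
\begin{tabular}{llll}
\hline
source & model & status & $\beta$\\
\hline
CAM, Ref.~\cite{odor} & Rule 18 & estimate & $0.2796(2)$\\
series, Ref.~\cite{jen} & bond DP & estimate & $0.276486(8)$\\
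mean-field bound, Ref.~\cite{ab} & bond DP & proved & $\le1$\\
\hline
Theorem 1 & all attractive lines & proved & $\le1/2$\\
Theorem 2 & bond DP & proved & $<1/2$\\
\hline
\end{tabular}
\end{table}

\end{document}
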